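\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\T{\mathbb T}
\newcommand\Sc{\mathcal S}
\newcommand\Ac{\mathcal A}
\newcommand\Cc{\mathcal C}
\newcommand\Kc{\mathcal K}
\newcommand\gf{\mathfrak g}
\newcommand\lf{\mathfrak l}
\newcommand\nf{\mathfrak n}
\newcommand\rf{\mathfrak r}
\newcommand\sfr{\mathfrak s}
\newcommand\vf{\mathfrak v}
\newcommand\ot{\mathbin{\overline\otimes}}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\SO{SO}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\PSL{PSL}
\DeclareMathOperator\Out{Out}
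\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Sym{Sym}

\begin{document}

\title[W$^*$-superrigidity of Lie groups]{W$^*$-superrigidity of connected Lie groups with the discrete topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected Lie group with trivial center, regarded as a discrete group. We show that every isomorphism of $LG$ onto the von Neumann algebra of a discrete group is implemented by a group isomorphism, a character and a unitary. This settles the non-separable version of Connes' rigidity problem in which a lattice is replaced by the whole Lie group. No assumption on rank or non-amenability is needed: the theorem covers $\SO(3)$, $\PSL_2(\R)$, $\PSL_2(\C)$, and the connected Euclidean, Poincar\'e and $ax+b$ groups. We also compute the fundamental groups and outer automorphism groups of these factors.
\end{abstract}

\maketitle

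\section{Introduction}

Murray and von Neumann associated a von Neumann algebra $L\Gamma$ to a discrete group $\Gamma$ in \cite{MvN43}. It is a factor exactly when $\Gamma$ is icc, that is, when its non-trivial conjugacy classes are infinite. By Connes' theorem \cite{Co76}, all countably infinite amenable icc groups give the same factor. At the other extreme, with lattices in Lie groups as the main examples, Connes asked whether an icc group with property (T) is determined by its factor \cite{Co82}. The first icc groups determined by their factors were found by Ioana, Popa and Vaes \cite{IPV}, and the first with property (T) by Chifan, Ioana, Osin and Sun \cite{CIOS}. In 2026 the question was answered negatively for general property (T) groups (see \cite{Zhou}), while a positive answer for property (T) lattices over local fields of characteristic zero appeared in \cite{OAI1}. All of these results concern countable groups.

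Non-separable factors can be more rigid than their separable counterparts. Popa used this in \cite{Po83} to show that the factors of uncountable free groups are prime. Boutonnet, Drimbe, Ioana and Popa solved the non-separable version of the free group factor problem in \cite{BDIP}. In particular, the factors $L(\R^{*n})$, $n\geq2$, are pairwise non-isomorphic, in contrast with the free group factors \cite{OAI2}. These factors still do not remember the group, since $L\R\cong L\T$. Our aim is to solve a non-separable version of Connes' problem: is a connected Lie group, with its topology forgotten, determined by its factor? We obtain this in the following strong sense.

\begin{defi}\label{def:super}
A discrete group $G$ is \textit{W$^*$-superrigid} if, for every discrete group $\Lambda$ and every $*$-isomorphism $\theta:LG\to L\Lambda$, there are a group isomorphism $\delta:G\to\Lambda$, a character $\chi:G\to\T$ and a unitary $w\in L\Lambda$ such that
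\[
\theta(u_g)=\chi(g)\,w^*v_{\delta(g)}w\qquad(g\in G).
\]
Here $u_g$ and $v_\lambda$ are the canonical unitaries of $LG$ and $L\Lambda$.
\end{defi}

\begin{rem}
For a Lie group $G$, the symbol $LG$ always denotes the von Neumann algebra of the underlying discrete group. If $G$ is connected, then so are its conjugacy classes. Hence $LG$ is a factor if and only if $G$ has trivial center.
\end{rem}

We prove in Theorem \ref{thm:main} that \textit{every connected Lie group with trivial center is W$^*$-superrigid}. Nothing is assumed about the measurability of $g\mapsto\theta(u_g)$, and no set-theoretic hypothesis is used. The class includes groups of rank one, compact groups, solvable groups, and extensions such as $\R^n\rtimes\SO(n)$ for $n\geq2$. For non-trivial groups $G,H$ in the class, we deduce
\begin{equation}\label{eq:stable}
(LG)^t\cong LH\quad\Longleftrightarrow\quad t=1\text{ and }G\cong H
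\end{equation}
and
\begin{equation}\label{eq:out}
\Out(LG)\cong\Hom(G,\T)\rtimes\Out(G),
\end{equation}
where all group homomorphisms are abstract ones.

We verify the height criterion of \cite{IPV}, and we use the comultiplication of $L\Lambda$ as in that paper. Locating a subalgebra by means of a non-separable commutant is an idea found in \cite{Po83,BDIP}. The use of $L(\Lambda^\omega)\subset(L\Lambda)^\omega$, and the passage from commuting subalgebras to subgroups of $\Lambda$, go back to Ioana's ultrapower technique \cite{Io12}; see also \cite{DHI}. The main new step turns relations in $G$ into lower bounds on height, through the counting estimate of Lemma \ref{lem:count}. We use linear relations for the radical, and relations of length three and four for the Levi factors.

\section{Background and Notation}

\subsection{Group von Neumann algebras and height}

We view a discrete group $\Gamma$ inside the unitary group of $L\Gamma$. For $x\in\ell^2\Gamma$, we write $x(\gamma)$ for its coefficients, $\supp_\Gamma x$ for its support, and $h_\Gamma(x)=\max_\gamma|x(\gamma)|$ for its \textit{height}. The projection onto $\ell^2F$, for $F\subset\Gamma$, is $P_F$. Traces are denoted by $\tau$ and trace-preserving conditional expectations by $E$.

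\begin{thm}[Theorem 3.1 in \cite{IPV}]\label{thm:IPV}
Let $\Gamma$ and $\Lambda$ be countable icc groups with $L\Gamma=L\Lambda$. If $\inf_{\gamma\in\Gamma}h_\Lambda(\gamma)>0$, then $w\T\Gamma w^*=\T\Lambda$ for some unitary $w\in L\Gamma$.
\end{thm}

\begin{thm}[\cite{Ka69,Sm72}]\label{thm:typeI}
If $\Gamma$ is a discrete group and $L\Gamma$ is of type I, then $\Gamma$ has an abelian subgroup of finite index.
\end{thm}

\begin{lemma}\label{lem:count}
For $1\leq i\leq n$, let $c_i\in\Gamma$ and let $z_i\in L\Gamma$ be supported in $A_i\subset\Gamma$. Put
\[
W=\{(a_1,\dots,a_n)\in A_1\times\dots\times A_n:a_1c_1\cdots a_nc_n=e\}.
\]
Suppose that $\{2,\dots,n\}=I\sqcup J$, and that the projections of $W$ to the coordinates in $I$ and to those in $J$ are both at most $r$-to-one. Then
\[
|\tau(z_1c_1\cdots z_nc_n)|\leq r\,h_\Gamma(z_1)\prod_{i\geq2}\|z_i\|_2.
\]
The hypothesis holds if $n=3$, the $A_i$ are subgroups, and $A_1\cap c_1A_2c_1^{-1}$ and $A_3\cap c_3A_1c_3^{-1}$ have order at most $r$.
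\end{lemma}

\begin{proof}
Truncating $z_1,\dots,z_n$ one after another, we may assume that they have finite support. The trace is then bounded by
\[
h_\Gamma(z_1)\sum_{a\in W}\ \prod_{i\in I}|z_i(a_i)|\prod_{j\in J}|z_j(a_j)|,
\]
and we apply the Cauchy--Schwarz inequality. In the last assertion, $a_3$ determines $a_1c_1a_2$ and $a_2$ determines $a_3c_3a_1$. Each leaves at most $r$ solutions.
\end{proof}

\subsection{Ultrapowers}

Fix a free ultrafilter $\omega$ on $\mathbb N$. The ultrapower group $\Gamma^\omega$ generates a copy of $L(\Gamma^\omega)$ with $L\Gamma\subset L(\Gamma^\omega)\subset(L\Gamma)^\omega$. For $x=(x_k)\in(L\Gamma)^\omega$, put $h_\Gamma(x)=\lim_\omega h_\Gamma(x_k)$. Thus $h_\Gamma(x)=0$ if and only if $x\perp L(\Gamma^\omega)$. Expansion in the orthonormal set $\Gamma^\omega$ shows that $E_{L(\Gamma^\omega)}$ maps $(L\Sigma)^\omega$ into $L(\Sigma^\omega)$ for every subgroup $\Sigma<\Gamma$. We apply Lemma \ref{lem:count} in ultrapowers coordinate by coordinate.

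\subsection{Intertwining}

Let $P,Q$ be subalgebras of a tracial von Neumann algebra $N$, with $Q$ unital. Following Popa \cite{Po06}, we write $P\prec Q$ if $1_PL^2N$ contains a non-zero $P$-$Q$-bimodule of finite right dimension. We write $P\prec^sQ$ if $Pp\prec Q$ for all non-zero projections $p$ in the relative commutant of $P$. We need the following facts from Section 2 of \cite{Po06} and Section 2.2 of \cite{DHI}. With nets in place of sequences they require no separability; compare Theorem 2.1 of \cite{BDIP}.
\begin{enumerate}[(a)]
\item If a group of unitaries generates $P$, then $P\not\prec Q$ if and only if it contains a net $(a_i)$ with $\|E_Q(xa_iy)\|_2\to0$ for all $x,y\in N$.
\item If $P\prec Q$ and $Q\prec^sQ_1$, then $P\prec Q_1$. Both relations persist when $N$ is enlarged.
\item For unital $P$, there is a central projection $z$ of $P'\cap N$, commuting with the normalizer of $P$, such that $Pz\prec^sQ$ and $P(1-z)\not\prec Q$.
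\end{enumerate}
We also use three standard consequences. If $P\prec^sQ$ and $Q$ is abelian, then $P$ is of type I. If $L\Sigma\prec LH$ and $H$ is amenable, then $\Sigma$ is amenable. If $\Sigma<\Gamma$, $H$ is normal in $\Gamma$ and $L\Sigma\prec LH$ in $L\Gamma$, then $[\Sigma:\Sigma\cap H]<\infty$.

A bimodule is \textit{bifinite} if it is non-zero and has finite left and right dimensions.

\begin{lemma}\label{lem:bifinite}
Let $N=LH=L\Gamma$, and let $U,W$ be unitaries in a larger tracial von Neumann algebra with $\langle U,W\rangle\neq0$. Suppose that distinct elements of $HUH$ are orthogonal, and likewise for $\Gamma W\Gamma$. Put $H_1=H\cap UHU^*$ and $\Gamma_1=\Gamma\cap W\Gamma W^*$. Then $L^2N$ contains a bifinite $LH_1$-$L\Gamma_1$-bimodule.
\end{lemma}

\begin{proof}
Define a non-zero contraction $T$ on $L^2N$ by $\langle Tx,y\rangle=\langle xW,Uy\rangle$. For $a\in H_1$ and $b\in\Gamma_1$ we have $T(axb)=(U^*aU)T(x)(W^*bW)$. So $T^*T$ is $LH_1$-$L\Gamma_1$-bimodular. Its traces in the commutants of the right and left actions are
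\[
\sum_{\gamma\in\Gamma/\Gamma_1}\sum_{\mu\in\Gamma}|\langle\gamma W\mu^{-1},U\rangle|^2
\quad\text{and}\quad
\sum_{g\in H_1\backslash H}\sum_{h\in H}|\langle W,g^{-1}Uh\rangle|^2.
\]
Both are at most $1$ by Bessel's inequality. Take the range of $1_{[\varepsilon,1]}(T^*T)$ for small $\varepsilon>0$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $\Ac\subset\Cc$ be abelian von Neumann algebras on a Hilbert space of finite $\Ac$-dimension. Every non-zero projection $q\in\Cc$ dominates a non-zero projection $p\in\Cc$ with $\Cc p=\Ac p$.
\end{lemma}

\begin{proof}
The algebra $\Ac'$ is finite of type I with center $\Ac$. A maximal abelian subalgebra of $\Ac'$ containing $\Cc$ therefore contains a non-zero abelian projection $f$ of $\Ac'$ with $f\leq q$. Then $\Cc f=\Ac f$. Let $p$ be the smallest projection of $\Cc$ above $f$.
\end{proof}

\subsection{Transverse unitaries}

For groups $\Gamma_0<\Gamma$ and $\gamma\in\Gamma$, write
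\[
\Gamma_0[\gamma]=\Gamma_0\cap\gamma\Gamma_0\gamma^{-1}.
\]

\begin{defi}
A pair $(U,U')$ of unitaries in $N$ is \textit{transverse} over a subalgebra $N_0$ if the $N_0$-bimodule generated by $U^*\otimes U'\in L^2N\otimes_{N_0}L^2N$ embeds in a multiple of the coarse bimodule $L^2N_0\otimes L^2N_0$.
\end{defi}

For $L\Gamma_0\subset L\Gamma$, this relative tensor product is $\ell^2(\Gamma\times_{\Gamma_0}\Gamma)$. Transversality then means that every point in the support of $U^*\otimes U'$ has finite stabilizer in $\Gamma_0\times\Gamma_0$. Indeed, an orbit with finite stabilizer gives a subrepresentation of the regular representation. An orbit with infinite stabilizer gives a representation disjoint from it, since its cyclic vector is fixed by an infinite subgroup. For $c\in\Gamma_0$, the stabilizer of the point $[\gamma^{-1}c,\gamma']$ is isomorphic to
\begin{equation}\label{eq:stab}
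\Gamma_0[\gamma]\cap c\,\Gamma_0[\gamma']\,c^{-1}.
\end{equation}

\begin{lemma}\label{lem:expand}
Let $U_1,\dots,U_n\in L\Gamma$ be unitaries. Suppose that $x_i\in(L\Gamma_0)^\omega$ commutes with $U_i$ and that $\tau(x_1\cdots x_n)\neq0$. Then there are $\gamma_i\in\supp_\Gamma U_i$, $f_i\in\Gamma$ and $c_i\in\Gamma_0$ such that, with
\[
\Sigma_i=\Gamma_0[\gamma_i],\qquad z_i=E_{(L\Sigma_i)^\omega}(\gamma_ix_if_i),
\]
we have $\tau(z_1c_1\cdots z_nc_n)\neq0$, and $\Sigma_i\cap c_i\Sigma_{i+1}c_i^{-1}$ is finite whenever $(U_i,U_{i+1})$ is transverse over $L\Gamma_0$. Indices are taken modulo $n$.
\end{lemma}

\begin{proof}
Let $E$ be the expectation onto $(L\Gamma_0)^\omega$, and consider one pair $(U,x)=(U_i,x_i)$. Write $U=\sum_ja_j\beta_j$, where $a_j\in L\Gamma_0$ and the $\beta_j\in\supp_\Gamma U$ lie in distinct cosets $\Gamma_0\beta_j$. For a finite partial sum $U_F$, put
\[
\Phi_F(x)=E(U_FxU_F^*)=\sum_{j,k\in F}a_jE(\beta_jx\beta_k^{-1})a_k^*.
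\]
Since $E(U_FU_F^*)\leq1$, we have $\|\Phi_F(x)\|\leq\|x\|$ and $\|E(U_F\zeta)\|_2\leq\|\zeta\|_2$ for all $\zeta$. As $x=E(UxU^*)$, it follows that
\[
\|x-\Phi_F(x)\|_2\leq2\|x\|\,\|U-U_F\|_2.
\]
If the set $\Gamma_0\cap\beta_j\Gamma_0\beta_k^{-1}$ is empty, then $E(\beta_jx\beta_k^{-1})=0$. If it contains $d$, then it equals $\Gamma_0[\beta_j]d=d\,\Gamma_0[\beta_k]$, and
\[
E(\beta_jx\beta_k^{-1})=E_{(L\Gamma_0[\beta_j])^\omega}(\beta_jx\beta_k^{-1}d^{-1})\,d.
\]

Substitute these approximations for all the $x_i$. Some term of the resulting finite sum has non-zero trace. Between cyclically consecutive expectations in this term stands a factor $a_k^*a'_l$, where $U_{i+1}=\sum_la'_l\beta'_l$. Expanding these factors one at a time, we can replace each by an element $c$ of its support while keeping the trace non-zero. Put $\gamma_i=\beta_j$ and $c_i=dc$.

The coefficient of $U_i^*\otimes U_{i+1}$ at $[\beta_k^{-1}c,\beta'_l]$ is $(a_k^*a'_l)(c)\neq0$. If the pair is transverse, then $\Gamma_0[\beta_k]\cap c\,\Gamma_0[\beta'_l]c^{-1}$ is finite by \eqref{eq:stab}. Conjugation by $d$ finishes the proof.
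\end{proof}

\subsection{Lie groups with trivial center}\label{sec:lie}

Let $G$ be a connected Lie group with trivial center, so that $\Ad$ is faithful. We refer to \cite{Kn} for the structure theory. Let $\gf=\rf\rtimes\lf$ be a Levi decomposition of the Lie algebra and let $\nf$ be the nilradical, so $[\gf,\rf]\subset\nf$. Let $\lf_0$ be the sum of the simple ideals of $\lf$ that commute with $\rf$. Write $R_0$ for the analytic normal subgroup with Lie algebra $\nf\oplus\lf_0$, and let
\[
V=C_G(R_0)
\]
be its centralizer.

\begin{lemma}\label{lem:V}
The exponential map is a group isomorphism from the center $\vf$ of $\nf$ onto $V$.
\end{lemma}

\begin{proof}
The Lie algebra of $V$ is an ideal, hence the sum of its intersections with $\rf$ and $\lf$. A simple ideal of $\lf$ centralizing $\nf$ acts trivially on $\nf$ and $\rf/\nf$. It therefore lies in $\lf_0$, and does not centralize $\lf_0$. An element $X\in\rf$ centralizing $\nf$ satisfies $(\ad X)^2=0$, so it lies in $\nf$. Thus $V$ has Lie algebra $\vf$. On $\vf$, the map $\exp$ is an injective homomorphism, because $\Ad(\exp X)=1+\ad X$.

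For $g\in V$, the map $\Ad g-1$ sends $\gf$ into $\vf$ and vanishes on $\nf$. It defines a $1$-cocycle of $\gf/\nf=\lf\oplus\rf/\nf$ with values in $\vf$. The Casimir element of $\lf$ and the elements of $\rf/\nf$ are central in the enveloping algebra and have no constant term. Hence they act as zero on $H^1(\gf/\nf,\vf)$. On their joint generalized kernel in $\vf$ the algebra $\gf$ acts nilpotently, so that kernel is zero, since $\gf$ has trivial center. Some linear combination of them is therefore invertible on $\vf$, and $H^1(\gf/\nf,\vf)=0$. Consequently $\Ad g=1+\ad X$ for some $X\in\vf$, and $g=\exp X$.
\end{proof}

From now on we treat $V$ as a real vector space, and write $gv$ for the conjugation action of $G$. It has no non-zero $G$-fixed vector.

\begin{lemma}\label{lem:relation}
Let $\xi$ be a vector in a finite-dimensional continuous real representation of $G$, and let $V_0<V$ be countable. There are $m\geq1$ and $g_1,\dots,g_m,h_0,\dots,h_m\in G$ such that
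\[
\xi+\sum_ig_i\xi=\sum_jh_j\xi,\qquad V_0\cap\sum_ig_iV_0=V_0\cap\sum_jh_jV_0=\{0\}.
\]
\end{lemma}

\begin{proof}
Let $W$ be the span of $\{g\xi-\xi:g\in G\}$, and define $\Psi_m:G^m\to W$ by $\Psi_m(g)=\sum_i(g_i\xi-\xi)$. Since $G$ is connected, the tangent spaces of $G\xi$ span $W$. So for large $m$, the map $\Psi_m$ is a submersion at some point $p$. Then $\Psi_{m+1}$ is a submersion at $(e,p)$, with the same value.

For $v_0,\dots,v_m\in V_0$ with $v_0\neq0$, the equation $v_0=\sum_ig_iv_i$ defines a proper analytic subset of $G^m$. Indeed, if it held identically, each of $v_1,\dots,v_m$ would be $G$-fixed and hence zero. So the two intersection conditions hold on comeager subsets of $G^m$ and $G^{m+1}$. By the Kuratowski--Ulam theorem, the images of these subsets are both comeager near $\Psi_m(p)$. They therefore meet.
\end{proof}

\section{Sparse sets and superrigidity of \texorpdfstring{$G$}{G}}

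In this section $G$ is a non-trivial connected Lie group with trivial center, with the notation of Section \ref{sec:lie}, and
\[
M=LG=L\Lambda
\]
for a discrete group $\Lambda$. Since $M$ is a factor, the two traces agree and $\Lambda$ is icc. Put $\Sc=L(\Lambda^\omega)\subset M^\omega$. Let $\Delta:M\to M\ot M$ be given by $\Delta(v_\lambda)=v_\lambda\otimes v_\lambda$. Because $\Lambda$ is icc, $\Delta(M)$ has trivial relative commutant.

\begin{defi}
A set $X\subset G$ is \textit{sparse} if $u_x=(u_{x_k})$ belongs to $\Sc$ for every sequence $x=(x_k)$ in $X$.
\end{defi}

Equivalently, for each $\varepsilon>0$ there is $n$ such that every $u_g$, $g\in X$, is within $\varepsilon$ in $\|\cdot\|_2$ of a linear combination of $n$ of the $v_\lambda$. Finite sets are sparse, and sparseness passes to inverses, finite unions and finite products. We will show that $G$ is sparse, treating first $V$, then the radical, and then the Levi factors.

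\begin{defi}
A countable dense subgroup $G_0<G$ is \textit{matched} if $LG_0=L\Lambda_0$ for a subgroup $\Lambda_0<\Lambda$. We denote this algebra by $M_0$. If $R<G$ is an analytic subgroup, then $g\in R$ is \textit{generic in $R$} over $G_0$ if
\[
a,b\in G_0,\quad ag=gb\qquad\Longrightarrow\qquad a=b\in C_G(R).
\]
\end{defi}

\begin{rem}\label{rem:generic}
Every countable subset of $M$ lies in some $M_0$: alternately adjoin the $\Lambda$-supports and $G$-supports of the group elements obtained so far. Finite index subgroups of $G_0$ are dense in $G$, so they have trivial centralizer. In particular $M_0$ is a factor.

The generic elements are comeager in $R$, because each excluded equation $ag=gb$ defines a proper analytic subset. If $g$ is generic, then $G_0[g]=G_0\cap C_G(R)$ and
\begin{equation}\label{eq:generic}
E_{M_0}(u_g^*xu_g)=E_{L(G_0\cap C_G(R))}(x)\qquad(x\in M_0).
\end{equation}

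Let $g,g'$ be generic in $R,R'$, and suppose $C_G(R)\cap C_G(R')=\{e\}$. By \eqref{eq:stab}, $(u_g,u_{g'})$ is transverse over $M_0$. This property depends only on the inclusion $M_0\subset M$, so we may use it with the groups $\Lambda_0<\Lambda$. Moreover, $(\Delta(u_g),\Delta(u_{g'}))$ is transverse over $M_0\ot M_0$. Indeed, with $Y=\Lambda\times_{\Lambda_0}\Lambda$, the vector associated to this pair is the image of $u_g^*\otimes u_{g'}$ under the diagonal isometry $\ell^2Y\to\ell^2(Y\times Y)$.
\end{rem}

\begin{lemma}\label{lem:normal}
Let $R$ be an analytic normal subgroup of $G$, and $C=C_G(R)$.
\begin{enumerate}[(i)]
\item For some $\Sigma<\Lambda$, the space $L^2M$ contains a bifinite $LC$-$L\Sigma$-bimodule.
\item For every $\Sigma<\Lambda$, if $L\Sigma\prec LC$, then $L\Sigma\prec^sLC$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Choose $\varepsilon>0$ such that $\{g\in R:h_\Lambda(u_g)\geq\varepsilon\}$ is non-meager. For each matched $G_0$, choose $g$ generic in $R$ over $G_0$, and $\lambda\in\Lambda$, with $|\langle u_g,v_\lambda\rangle|\geq\varepsilon$. These choices define unitaries $U,W$ in the ultrapower of $M$ along a cofinal ultrafilter on the directed set of matched subgroups. Genericity gives $G\cap UGU^*=C$. Now apply Lemma \ref{lem:bifinite}.

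(ii) Let $\Sigma_0$ be given by (i), so that $LC\prec L\Sigma_0$ and $L\Sigma_0\prec LC$. By fact (a) and normality of $C$, there are finite sets $F\subset\Lambda$, $F'\subset G$ and $\varepsilon>0$ with
\[
\|P_{F\Sigma_0F}(u_a)\|_2\geq\varepsilon\quad(a\in C),\qquad
\|P_{F'C}(v_\lambda)\|_2\geq\varepsilon\quad(\lambda\in F\Sigma_0F).
\]
For $a\in C$ we get
\[
\|P_{F'C\times G}\Delta(u_a)\|_2^2=\sum_\lambda|\langle u_a,v_\lambda\rangle|^2\,\|P_{F'C}(v_\lambda)\|_2^2\geq\varepsilon^4.
\]
So $\Delta(LC)\prec LC\ot M$. All the $\Delta(u_g)$ normalize $\Delta(LC)$, and fact (c) gives $\Delta(LC)\prec^sLC\ot M$.

Let $B=L\Sigma\prec LC$, and let $z\neq0$ be the projection from fact (c). By fact (b), $\Delta(B)\Delta(z)\prec^sLC\ot M$. Choose a net $v_{\sigma_i}(1-z)$ witnessing $B(1-z)\not\prec LC$. Then $v_{\sigma_i}(1-z)\otimes v_{\sigma_i}$ witnesses
\[
\Delta(B)((1-z)\otimes1)\not\prec LC\ot M.
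\]
Fact (c), applied to $\Delta(B)$, shows that $\Delta(z)$ and $(1-z)\otimes1$ are orthogonal. The trace of their product is $\tau(z)\tau(1-z)$, so $z=1$.
\end{proof}

\begin{prop}\label{prop:V}
The group $V$ is sparse.
\end{prop}

\begin{proof}
Put $A=LV$. By Lemma \ref{lem:normal} and Theorem \ref{thm:typeI}, there is an abelian subgroup $\Omega<\Lambda$ such that $L^2M$ contains a bifinite $A$-$B$-bimodule, where $B=L\Omega$. Apply Lemma \ref{lem:local} twice to the abelian algebra generated by the left and right actions. We obtain a vector $w\neq0$ with $Aw=wB$. Let $z\in B$ be the smallest projection with $wz=w$. There is a surjective normal $*$-homomorphism $\alpha:A\to Bz$ with
\[
xw=w\alpha(x)\qquad(x\in A).
\]
By polar decomposition, we may assume that $w$ is a partial isometry in $M$.

Fix $\xi\in V$ and real numbers $r_k$, and put $x=(u_{r_k\xi})\in A^\omega$. Choose a matched $G_0$ containing all $r_k\xi$, with $w\in M_0$. Put $V_0=V\cap G_0$ and $\Omega_0=\Omega\cap\Lambda_0$. Applying $E_{M_0}$ to $Aw=wB$ gives $\alpha(LV_0)=(L\Omega_0)z$.

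\smallskip
\textit{Claim.} For $g\in G$, every non-zero projection $q\in Bz$ dominates a non-zero projection $p\in B$ such that $\alpha(L(gV_0))p=(L\Sigma)p$ for some $\Sigma<\Omega$.
\smallskip

Since $M_0$ is a factor, $M_0wM_0$ spans a weakly dense subspace of $M_0$. So $qw^*u_gu_aw\neq0$ for some $a\in G_0$. As $aV_0=V_0$, we may replace $g$ by $ga$ and assume $t=qw^*u_gw\neq0$. We have $\alpha(y)t=t\alpha(u_g^*yu_g)$ for $y\in A$. Hence
\[
qt=t,\qquad Bt=tB,\qquad\alpha(L(gV_0))t=t\,L\Omega_0.
\]
These identities also hold for a non-zero component $t'$ of $t$ on a double coset $\Omega\lambda\Omega$. The left and right translations of this double coset generate an abelian group $\widetilde\Omega$, which acts simply transitively on it. Use subscripts $l,r$ for the two embeddings of $\Omega$ in $\widetilde\Omega$, and of $B$ in $L\widetilde\Omega$. View $t'$ in $L^2(L\widetilde\Omega)$, and let $f$ be its support projection. Then
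\[
q_lf=f,\qquad B_lf=B_rf=(L\widetilde\Omega)f,\qquad\alpha(L(gV_0))_lf=(L\Omega_0)_rf.
\]
For each $\gamma\in\widetilde\Omega$ we have $\gamma f=bf$ with $b\in B_l$ unitary, so $\|E_{B_l}(\gamma f)\|_2=\|E_{B_l}(f)\|_2>0$. The sum of the squares of these numbers over $\widetilde\Omega/\Omega_l$ is $\|f\|_2^2$. Thus $\Omega_l$ has finite index.

Define $\Sigma<\Omega$ by $\Sigma_l=\Omega_l\cap(\Omega_0)_r$, a finite index subgroup of $(\Omega_0)_r$. Lemma \ref{lem:local} gives a projection $f'\in(L\Omega_0)_r$ with $ff'\neq0$ and $(L\Omega_0)_rf'=(L\Sigma)_lf'$. The support $p\in B$ of the homomorphism $b\mapsto b_lff'$ satisfies the claim.

Now apply Lemma \ref{lem:relation} to $\xi$, and put $V_1=V_0$, $V_2=\sum_ig_iV_0$ and $V_3=\sum_jh_jV_0$. Multiplying the relation by $r_k$ gives $x=x_2^*x_3$ with unitaries $x_i\in(LV_i)^\omega$. By repeated use of the claim, $z$ is a sum of non-zero projections $p\in B$ for each of which there are $\Sigma_i<\Omega$ with
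\[
\alpha(LV_i)p=(L\Sigma_i)p\qquad(i=1,2,3).
\]

Fix such a $p$. We show that $\Sigma_1\cap\Sigma_i$ is finite for $i=2,3$. Let $\tilde p\in A$ be the projection for which $\alpha$ restricts to an isomorphism $A\tilde p\to Bp$. Suppose that $\sigma_n\in\Sigma_1\cap\Sigma_i$ are distinct. Lift $v_{\sigma_n}p$ to unitaries $a_n\in LV_1$ and $b_n\in LV_i$. Then $a_n\tilde p=b_n\tilde p\to0$ weakly. So
\[
E_{LV_1}(b_n\tilde p)=a_nE_{LV_1}(\tilde p)
\]
is weakly null and has constant non-zero $2$-norm. But $V_1\cap V_i=\{0\}$, so $b\mapsto E_{LV_1}(b\tilde p)$ is a Hilbert--Schmidt operator on $\ell^2V_i$. This is a contradiction.

Apply $\alpha$ coordinatewise, and lift $\alpha(x)p$, $\alpha(x_2)p$, $\alpha(x_3)p$ to unitaries $y_i\in(L\Sigma_i)^\omega$, $i=1,2,3$. The element $y=y_1-E_\Sc(y_1)\in(L\Sigma_1)^\omega$ has $h_\Lambda(y)=0$. Approximating $p$ by finitely supported elements and using Lemma \ref{lem:count} in $\Omega$, we get
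\[
\|yp\|_2^2=\tau(y^*y_1p)=\tau(y^*y_2^*py_3)=0.
\]
Thus $\alpha(x)p=y_1p\in\Sc$. Summing over $p$ gives $xw=w\alpha(x)\in\Sc$.

The same holds with $g^{-1}\xi$ in place of $\xi$, so $xu_gw\in\Sc$ for all $g\in G$. Since $MwM$ spans a weakly dense subspace of $M$, we obtain $x\in\Sc$. Every line in $V$ is therefore sparse, and $V$ is a finite sum of lines.
\end{proof}

The next lemma lets us compute with the basis $G$ inside $LV$.

\begin{lemma}\label{lem:folner}
We have $\Sc\cap(LV)^\omega=L(V^\omega)$.
\end{lemma}

\begin{proof}
Proposition \ref{prop:V} gives the inclusion $\supset$. If it is strict, then some $z\in(LV)^\omega$ has $h_G(z)=0$ and $h_\Lambda(z)>0$. So for some $\delta>0$ there are finitely supported $y\in\ell^2V$ with $\|y\|_2\leq1$, $h_\Lambda(y)\geq\delta$, and $h_G(y)$ arbitrarily small.

Put $c(\mu,a)=\langle u_a,v_\mu\rangle$. Since $V$ is sparse,
\[
\varepsilon(\eta):=\sup_{a\in V}\ \sum_{\mu:\,|c(\mu,a)|\leq\eta}|c(\mu,a)|^2\longrightarrow0\qquad(\eta\to0).
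\]
Choose $\eta_0>0$ with $\varepsilon(\eta_0)\leq\delta^2/4$, put $\beta=\delta\eta_0/4$, and choose $\eta>0$ with $2\varepsilon(\eta)<\eta_0^2\beta^2$. Take $y$ as above with $h_G(y)\leq\beta\eta$. Let $F\subset V$ be its support, and choose $\lambda$ with $|\langle y,v_\lambda\rangle|\geq\delta$.

For $a\in V$, expand the second $u_a$ in $|\langle u_ay,u_av_\lambda\rangle|\geq\delta$. Its coefficients of modulus at most $\eta_0$ contribute at most $\delta/2$, and the others have $\ell^1$-norm at most $1/\eta_0$. So there is $\mu(a)\in\Lambda$ with
\[
|c(\mu(a),a)|>\eta_0,\qquad\Big|\sum_{b\in a+F}y(b-a)\,c(\mu(a)\lambda,b)\Big|\geq2\beta.
\]
The terms with $|c(\mu(a)\lambda,b)|>\eta$ contribute at most $h_G(y)/\eta\leq\beta$. By Cauchy--Schwarz,
\[
\sum_{b\in a+F:\ |c(\mu(a)\lambda,b)|\leq\eta}|c(\mu(a)\lambda,b)|^2\geq\beta^2.
\]
The map $a\mapsto\mu(a)$ is at most $\eta_0^{-2}$-to-one. As $V$ is abelian, there is a non-empty finite set $K\subset V$ with $|K+F|\leq2|K|$. Summing over the distinct values $\mu(a)$, $a\in K$, gives $\eta_0^2\beta^2|K|\leq2\varepsilon(\eta)|K|$. This contradicts the choice of $\eta$.
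\end{proof}

\begin{lemma}\label{lem:correct}
Let $R<G$ be an analytic subgroup with abelian centralizer $C$. Let $x=(x_k)$ be a sequence in a matched subgroup $G_0$ such that $u_xu_gu_x^*\in\Sc$ for all $g\in R$. Then $u_xy\in\Sc$ for some unitary $y\in L(C\cap G_0)^\omega$.
\end{lemma}

\begin{proof}
Put $\Ac=L(C\cap G_0)^\omega$ and $Y=\{y\in\Ac:u_xy\in\Sc\}$. Let $g$ be generic in $R$, and $W=u_xu_gu_x^*$. By \eqref{eq:generic}, $\Ac$ is the commutant of $u_g$ in $M_0^\omega$. For $y\in\Ac$, the element $s=E_\Sc(u_xy)\in M_0^\omega$ satisfies $su_g=Ws$. Hence $u_x^*s\in\Ac$, which means that
\[
E_\Sc(u_x\Ac)\subset u_xY.
\]
The space $Y$ is a weakly closed $(\Ac\cap\Sc)$-module with $Y^*Y\subset\Ac\cap\Sc$. So it contains the polar parts of its elements. Let $y_0\in Y$ be the sum of a maximal family of partial isometries in $Y$ with orthogonal supports, and put $q=1-y_0^*y_0\in\Ac\cap\Sc$. Then $Yq=0$, so $E_\Sc(u_xq\Ac)=0$. Equivalently,
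\begin{equation}\label{eq:vanish}
E_\Ac(su_xq)=0\qquad(s\in\Sc).
\end{equation}

Suppose $q\neq0$. The element
\[
W'=u_xqu_gu_x^*=\big(1-(u_xy_0)(u_xy_0)^*\big)W
\]
lies in $\Sc$, so it has a non-zero coefficient at some $(\mu_k)\in\Lambda^\omega$. The projections $P_{\Lambda_0\mu\Lambda_0}$ are $M_0$-bimodular, so $\lim_\omega\|P_{\Lambda_0\mu_k\Lambda_0}(u_g)\|_2>0$. Only finitely many double cosets carry a given positive amount of the norm of $u_g$. Hence $(\mu_k)=a\mu b$ with $\mu\in\Lambda$ and $a,b\in\Lambda_0^\omega$.

Thus $v_a^*W'v_b^*$ is not orthogonal to $M$. Its coordinates are supported in $G_0gG_0$, so it is not orthogonal to some $u_{cgd}$ with $c,d\in G_0$. However, \eqref{eq:generic} and \eqref{eq:vanish} give
\[
\langle v_a^*W'v_b^*,u_{cgd}\rangle=\tau\big(E_\Ac(u_c^*v_a^*u_xq)\,u_x^*v_b^*u_d^*\big)=0.
\]
So $q=0$, and $y_0$ is unitary.
\end{proof}

\begin{prop}\label{prop:radical}
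The radical of $G$ is sparse.
\end{prop}

\begin{proof}
Let $0=\nf_0\subset\dots\subset\nf_d=\nf$ be the upper central series of $\nf$, and put $\nf_{d+1}=\rf$. These are ideals of $\gf$ with abelian successive quotients. Let $N_l$ be the analytic subgroup of $\nf_l$. Passing to the universal cover of $N_{l+1}$, we see that a product $\prod_j\exp Y_j$ with $Y_j\in\nf_{l+1}$ lies in $N_l$ whenever $\sum_jY_j\in\nf_l$. We also see that $N_{l+1}$ is a product of $N_l$ and finitely many one-parameter subgroups. So, assuming that $N_l$ is sparse, it suffices to prove $u_x\in\Sc$ for $x=(\exp r_kX)$, where $X\in\nf_{l+1}$ and $r_k\in\R$. Choose a matched $G_0$ containing this sequence.

If $l=d$, then $xgx^{-1}\in N_l^\omega g$ for all $g\in G$. Lemma \ref{lem:correct} with $R=G$ gives $u_x\in\Sc$.

If $l<d$, then $xgx^{-1}\in N_l^\omega g$ for all $g\in R_0$. Lemma \ref{lem:correct} gives a unitary $y\in(LV_0)^\omega$, where $V_0=V\cap G_0$, such that $s=u_xy\in\Sc$. Apply Lemma \ref{lem:relation} to the image of $X$ in $\nf_{l+1}/\nf_l$. Put $y_2=\prod_iu_{g_i}yu_{g_i}^*$ and $y_3=\prod_ju_{h_j}yu_{h_j}^*$. Since $N_{l+1}$ commutes with $V$,
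\[
s\,\Big(\prod_iu_{g_i}su_{g_i}^*\Big)\Big(\prod_ju_{h_j}su_{h_j}^*\Big)^*=u_n\,yy_2y_3^*
\]
for some $n\in N_l^\omega$. Hence $c=yy_2y_3^*$ belongs to $\Sc\cap(LV)^\omega=L(V^\omega)$.

The element $y'=y-E_{L(V^\omega)}(y)\in(LV_0)^\omega$ has $h_G(y')=0$. The coordinates of $y_2$ and $y_3$ are supported in subgroups meeting $V_0$ trivially. Lemma \ref{lem:count}, with $r=1$, gives $\tau(y'^*y_2^*u_ay_3)=0$ for all $a\in V^\omega$. Therefore
\[
\|y'\|_2^2=\tau(y'^*y)=\tau(y'^*y_2^*cy_3)=0.
\]
So $y\in L(V^\omega)\subset\Sc$, and $u_x\in\Sc$.
\end{proof}

We turn to the Levi factors. Most of them are handled by a relation of length three.

\begin{lemma}\label{lem:triangle}
Let $R_1,R_2,R_3<G$ be analytic subgroups, with centralizers $C_1,C_2,C_3$. If $C_1\cap C_2=C_1\cap C_3=\{e\}$, then $C_1\cap C_2C_3$ is sparse.
\end{lemma}

\begin{proof}
Let $x_i$ be sequences in $C_i$ with $x_1=x_2x_3$. Choose a matched $G_0$ containing them, and $g_i$ generic in $R_i$. The element $y=u_{x_1}-E_\Sc(u_{x_1})\in M_0^\omega$ commutes with $u_{g_1}$ and has $h_\Lambda(y)=0$. Moreover $\|y\|_2^2=\tau(y^*u_{x_2}u_{x_3})$.

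If $y\neq0$, apply Lemma \ref{lem:expand} to this trace, with $\Lambda_0<\Lambda$ and $U_i=u_{g_i}$. The pairs $(U_1,U_2)$ and $(U_3,U_1)$ are transverse by Remark \ref{rem:generic}, and the resulting $z_1$ has height zero. Lemma \ref{lem:count} gives $\tau(z_1c_1z_2c_2z_3c_3)=0$, a contradiction.
\end{proof}

In the next four lemmas, $\lf_1$ is a simple ideal of $\lf$ and $D$ is its analytic subgroup. Since $G$ is linear, $D$ has finite center.

\begin{rem}\label{rem:arc}
If $0\neq X\in\lf_1$ and $\exp([-\varepsilon,\varepsilon]X)$ is sparse for some $\varepsilon>0$, then all compact subsets of $D$ are sparse. Indeed, the conjugates of $X$ span $\lf_1$, so a finite product of conjugates of this arc is a neighborhood of $e$ in $D$.
\end{rem}

\begin{lemma}\label{lem:noncompact}
If $\lf_1$ is non-compact, then $D$ is sparse.
\end{lemma}

\begin{proof}
Let $X\in\lf_1$ be non-zero and nilpotent. Extend it to an $\mathfrak{sl}_2$-triple $(X,H,Y)$ in $\lf_1$. Let $R_1$ and $R_2$ be the analytic subgroups of the centralizers of $X$ and $H$ in $\gf$. Put $n=\exp X\in R_1$ and $R_3=nR_2n^{-1}$.

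An element of $C_1\cap C_2$ fixes $X$ and $H$, hence also $Y$, which they determine. It fixes $\ker(\ad X)$ pointwise, and this space generates $\gf$ under $\ad Y$. So $C_1\cap C_2=\{e\}$. Conjugating by $n$ gives $C_1\cap C_3=\{e\}$. We have
\[
\exp\big((\mathrm e^{2t}-1)X\big)=\exp(tH)\cdot n\exp(-tH)n^{-1}\in C_1\cap C_2C_3.
\]
By Lemma \ref{lem:triangle} and taking inverses, $\exp(\R X)$ is sparse.

Every $\mathfrak{sl}_2$-triple in $\lf_1$ integrates to a homomorphism $\SL_2(\R)\to G$, because $G$ is linear. Each diagonal matrix in $\SL_2(\R)$ is a product of four elementary matrices, so $\exp(\R H)$ is sparse too. In an Iwasawa decomposition $D=KAN$, the groups $A$ and $N$ are finite products of one-parameter groups of these two kinds. The compact group $K$ is sparse by Remark \ref{rem:arc}.
\end{proof}

If $\lf_1\subset\lf_0$, then $\lf_1$ is a direct summand of $\gf$. In that case $G=D\times G'$, where both factors are connected and have trivial center.

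\begin{lemma}\label{lem:higher}
If $\lf_1\subset\lf_0$ is compact of rank at least two, then $D$ is sparse.
\end{lemma}

\begin{proof}
Let $T$ be a maximal torus of $D$. The simple roots identify $T$ with a power of $\T$. Choose adjacent simple roots $\alpha,\beta$, and let $\Psi$ be the set of the other simple roots. Let $R_1,R_2,R_3$ be generated by $T$, $G'$, the three-dimensional subgroups attached to the roots in $\Psi$, and the one attached to $\alpha$, $\beta$, $\alpha+\beta$, respectively. Their centralizers are the common kernels in $T$ of the roots used. In the coordinates $(\alpha,\beta)$ these are the circles $\{(1,z)\}$, $\{(z,1)\}$ and $\{(z,z^{-1})\}$. Apply Lemma \ref{lem:triangle} and Remark \ref{rem:arc}.
\end{proof}

The remaining cases use a relation of length four. Let $\sfr\subset\gf$ be isomorphic to $\mathfrak{su}(2)$, and let $X_1,\dots,X_4\in\sfr$ be such that any three are linearly independent. Put $T_j=\exp(\R X_j)$. By the inverse function theorem, for small $\varepsilon>0$ there are continuous curves $t_j:[-\varepsilon,\varepsilon]\to T_j$ such that $t_j(0)=e$, $t_4$ is injective, and
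\begin{equation}\label{eq:four}
t_1(a)=\exp(aX_1),\qquad t_1(a)t_2(a)t_3(a)t_4(a)=e.
\end{equation}
Given a sequence $a_k\in[-\varepsilon,\varepsilon]$, write $x_j=(t_j(a_k))_k$. By Remark \ref{rem:arc}, if $\sfr\subset\lf_1$ and $D$ is compact, it suffices to show that $u_{x_1}\in\Sc$ for all such sequences.

\begin{lemma}\label{lem:SO3}
If $\lf_1\subset\lf_0$ is compact of rank one, then $D$ is sparse.
\end{lemma}

\begin{proof}
Here $D=\SO(3)$, and we use \eqref{eq:four} with $\sfr=\lf_1$. We may assume that $(a_k)$ is not constant on any set in $\omega$. Choose a matched $G_0$ containing the four sequences. By adding a step to the construction in Remark \ref{rem:generic}, we arrange that $G_0=D_0\times G_0'$, where $D_0=\SO(3,\mathbb F)$ for a countable real closed field $\mathbb F\subset\R$. Let $g_j$ be generic in $T_j\times G'$, whose centralizer is $T_j$.

\smallskip
\textit{Claim.} If $\lambda\in\supp_\Lambda u_{g_j}$ and $h\in\supp_Gv_\lambda$, then $G_0[h]=C\times F$, where $F<G'_0$ is finite, and $C$ is either trivial or equal to $S\cap D_0$ for a circle subgroup $S<D$ with axis defined over $\mathbb F$.
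\smallskip

Write $h=(d,h')$, so $G_0[h]=D_0[d]\times G_0'[h']$. If a non-trivial element of $D_0[d]$ has unit axis vector $p$, then $p,d^{-1}p\in\mathbb F^3$. Then $D_0[d]$ contains all the rotations in $D_0$ about $p$. If two different axes occur, then $d\in D_0$. So $D_0[d]$ either has the form stated for $C$ or equals the non-amenable group $D_0$.

Lemma \ref{lem:bifinite}, applied to $N=M_0$ with the pairs $(u_h,v_\lambda)$ and $(u_{g_j},v_\lambda)$, gives
\[
L(G_0[h])\prec L(\Lambda_0[\lambda]),\qquad L(\Lambda_0[\lambda])\prec L(T_j\cap G_0).
\]
Hence $\Lambda_0[\lambda]$ and $G_0[h]$ are amenable, which excludes $D_0[d]=D_0$. Since $D=C_G(G')$, Lemma \ref{lem:normal} gives $L(\Lambda_0[\lambda])\prec^sLD$. Thus $L(G_0[h])\prec LD$, and $G_0'[h']$ is finite. This proves the claim.

Suppose that $y=u_{x_1}-E_\Sc(u_{x_1})$ is non-zero. It lies in $M_0^\omega$ and commutes with $u_{g_1}$. By \eqref{eq:four},
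\[
\tau\big(\Delta(y)\Delta(u_{x_2})\Delta(u_{x_3})\Delta(u_{x_4})\big)=\tau(yu_{x_1}^*)=\|y\|_2^2\neq0.
\]
Apply Lemma \ref{lem:expand} with $G_0\times G_0<G\times G$ and $U_j=\Delta(u_{g_j})$. All consecutive pairs are transverse by Remark \ref{rem:generic}. We obtain
\begin{equation}\label{eq:nonzero}
\tau(z_1c_1z_2c_2z_3c_3z_4c_4)\neq0,
\end{equation}
where $z_j\in(L\Sigma_j)^\omega$, each $\Sigma_j$ is a product of two groups as in the claim, and all $\Sigma_j\cap c_j\Sigma_{j+1}c_j^{-1}$ are finite.

For $b\in M$, the Cauchy--Schwarz inequality gives $h_{G\times G}(\Delta(b))\leq h_\Lambda(b)$. Hence $h_{G\times G}(z_1)=0$. Also, for each $f\in G$,
\[
\sum_{t\in G}\|P_{\{f\}\times G}\Delta(u_t)\|_2^2=\sum_{t,\lambda}|\langle u_t,v_\lambda\rangle|^2|\langle u_f,v_\lambda\rangle|^2=1,
\]
and likewise in the other coordinate. Along $\omega$, the sequence $x_4$ leaves every finite set. So, for every finite $F\subset G$, we can represent $z_4$ by a bounded sequence supported in $\Sigma_4\cap(G\setminus F)^2$.

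We now count the solutions $\sigma_j\in\Sigma_j$ of $\sigma_1c_1\cdots\sigma_4c_4=e$. Their number is bounded once $\sigma_3,\sigma_4$ are fixed, since $\Sigma_1\cap c_1\Sigma_2c_1^{-1}$ is finite. If instead $\sigma_2$ is fixed, then so is
\[
\sigma_3\cdot(c_3\sigma_4c_3^{-1})\cdot(c_3c_4\sigma_1c_4^{-1}c_3^{-1}).
\]
Consider one of the two coordinates of $G\times G$. The $G'$-components of the three factors range over finite groups. Their $D$-components lie in circles $S_1,S_2,S_3$. The claim and the finite intersections allow us to take $S_1\neq S_2$ and $S_2\neq S_3$.

Let $p_i$ be a unit axis vector of $S_i$. A product $d=s_1s_2s_3$ with $s_i\in S_i$ determines $\langle p_1,s_2p_3\rangle=\langle p_1,dp_3\rangle$. As a function of the angle $\vartheta$ of $s_2$, this has the form $a+b\cos(\vartheta-\vartheta_0)$ with $b\neq0$. So there are at most two choices of $s_2$. Each determines $s_1$ and $s_3$, unless $s_2p_3=\pm p_1$. This exception occurs for at most two elements of $S_2$, which do not depend on $d$.

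Consequently there is a finite $F\subset G$ such that fixing $\sigma_2$ leaves a bounded number of solutions with $\sigma_4\in(G\setminus F)^2$. Lemma \ref{lem:count}, with $I=\{2\}$ and $J=\{3,4\}$, contradicts \eqref{eq:nonzero}.
\end{proof}

\begin{lemma}\label{lem:acting}
If $\lf_1$ is compact and not contained in $\lf_0$, then $D$ is sparse.
\end{lemma}

\begin{proof}
Let $\sfr\subset\lf_1$ be a principal $\mathfrak{su}(2)$ subalgebra \cite{Ko59}, with analytic subgroup $S$. It contains an element $X$ whose centralizer in $\lf_1$ is a Cartan subalgebra $\mathfrak t$. The raising and lowering elements in its complexification have non-zero components in all the simple root spaces and their negatives, respectively. Hence $\sfr$ and $\mathfrak t$ generate $\lf_1$.

Let $R$ be the analytic subgroup whose Lie algebra is the sum of $\rf$ and the centralizer of $X$ in $\lf$. It contains $R_0$. So $C=C_G(R)$ is a linear subspace of $V$, annihilated by $X$. As $R$ and $S$ generate $G$, it contains no non-zero $S$-fixed vector. Thus $C$ projects injectively to the sum of the non-trivial irreducible $S$-summands of $V$.

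In a non-trivial irreducible complex representation of $\sfr$, the kernel of $X$ is zero or a line. In the second case the representation has dimension at least three and is spanned by the translates of that line. So three translates of the kernel are linearly independent, outside a proper analytic subset of $S^3$. We can therefore choose $k_1,\dots,k_4\in S$ such that any three of the vectors $X_j=\Ad(k_j)X$, and any three of the subspaces $C_j=k_jC$, are linearly independent. Use \eqref{eq:four} with these $X_j$, and with $\varepsilon$ so small that any three of
\begin{equation}\label{eq:subspaces}
C_1,\quad t_1(a)C_2,\quad t_1(a)t_2(a)C_3,\quad t_1(a)t_2(a)t_3(a)C_4
\end{equation}
remain independent for $|a|\leq\varepsilon$.

Commutators of elements of $T_j$ with elements of $k_jRk_j^{-1}$ lie in the radical. By Proposition \ref{prop:radical} and Lemma \ref{lem:correct}, there are unitaries $y_j\in(LC_j)^\omega$ with $y_ju_{x_j}=u_{x_j}y_j\in\Sc$. By \eqref{eq:four}, the product of these four elements is $c=y_1y_2'y_3'y_4'$, where the $k$-th coordinates of the four factors are supported in the subspaces \eqref{eq:subspaces} for $a=a_k$. Lemma \ref{lem:folner} gives $c\in L(V^\omega)$.

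Put $y=y_1-E_{L(V^\omega)}(y_1)\in(LC_1)^\omega$, so $h_G(y)=0$. Approximate $c$ by linear combinations of the $u_v$, $v\in V^\omega$, and apply Lemma \ref{lem:count} in $V$ with $I=\{2\}$, $J=\{3,4\}$ and $r=1$. We get
\[
\|y\|_2^2=\tau(y^*y_2'^*y_3'^*y_4'^*c)=0.
\]
So $y_1\in\Sc$, and hence $u_{x_1}\in\Sc$.
\end{proof}

We can now assemble the proof.

\begin{thm}\label{thm:main}
Every connected Lie group with trivial center, regarded as a discrete group, is W$^*$-superrigid.
\end{thm}

\begin{proof}
We may assume that $G$ is non-trivial, and we identify $LG$ with $L\Lambda$ through the given isomorphism. The group $G$ is the product of its radical and the analytic subgroups of the simple ideals of $\lf$. By Proposition \ref{prop:radical} and Lemmas \ref{lem:noncompact}--\ref{lem:acting}, $G$ is sparse. In particular, $\inf_{g\in G}h_\Lambda(u_g)>0$.

Fix a matched subgroup $G_0$, and let $G_1\supset G_0$ be any other. Theorem \ref{thm:IPV} gives unitaries $w_i\in LG_i$ with $w_i\T G_iw_i^*=\T\Lambda_i$ for $i=0,1$. The unitary $w=w_1^*w_0$ satisfies $wu_gw^*\in\T u_{\rho(g)}$ for a homomorphism $\rho:G_0\to G_1$. So the function $k\mapsto|\langle w,u_k\rangle|$ is invariant under the action $k\mapsto\rho(g)kg^{-1}$ of $G_0$. Each point of its support has a finite orbit. If $k,k'$ are two such points, then $k^{-1}k'$ centralizes a finite index subgroup of $G_0$, and so $k=k'$.

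Thus $w\in\T G_1$, and $w_0\T G_1w_0^*=\T\Lambda_1$. Keeping $w_0$ fixed and letting $G_1$ vary, we get $w_0\T Gw_0^*=\T\Lambda$. The formula $w_0u_gw_0^*=\chi(g)v_{\delta(g)}$ defines the required $\chi$ and $\delta$.
\end{proof}

\section{Further results and applications}

The class in Theorem \ref{thm:main} is closed under direct products. This allows us to treat amplifications.

\begin{thm}\label{thm:stable}
Let $G$ and $H$ be non-trivial connected Lie groups with trivial center. Then \eqref{eq:stable} and \eqref{eq:out} hold. In particular, $LG$ has trivial fundamental group.
\end{thm}

\begin{proof}
An isomorphism $(LG)^t\cong LH$ gives an irreducible $LG$-$LH$-bimodule $\Kc$ whose two dimensions are $t$ and $1/t$. The $L(G\times H)$-$L(H\times G)$-bimodule $\Kc\otimes\overline\Kc$ has both dimensions equal to $1$, so it comes from an isomorphism. By Theorem \ref{thm:main}, it is $\ell^2(H\times G)$, with the left action given by a character and an isomorphism $\delta:G\times H\to H\times G$.

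As an $L(G\times\{e\})$-$L(H\times\{e\})$-bimodule, it is a multiple of the bifinite bimodule $\Kc$. Hence the normal subgroups $\delta(G\times\{e\})$ and $H\times\{e\}$ are commensurable. A connected Lie group is generated by divisible subgroups, so it has no proper subgroup of finite index. The two subgroups are therefore equal, and $G\cong H$. Now $\ell^2(H\times\{e\})$ is an irreducible sub-bimodule with both dimensions $1$. It must be isomorphic to $\Kc$, so $t=1$.

By Theorem \ref{thm:main}, every automorphism of $LG$ is, up to an inner one, of the form $u_g\mapsto\chi(g)u_{\delta(g)}$. If such a map equals $\Ad w$, then the support argument in the proof of that theorem gives $w\in\T G$. So $\chi=1$ and $\delta$ is inner. This proves \eqref{eq:out}.
\end{proof}

\begin{rem}
Abstractly isomorphic connected simple Lie groups with trivial center are isomorphic as Lie groups \cite{vdW,BT}. So their factors, even up to amplification, classify them. If such a group is compact, then it is perfect and its abstract automorphisms are continuous \cite{vdW}. Then $\Out(LG)$ is the automorphism group of the Dynkin diagram. For example, every automorphism of $L(\SO(3))$ is inner.
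\end{rem}

\begin{rem}
For solvable $G$ the factor $LG$ is injective. Thus $\R\rtimes\R_{>0}$, $\C\rtimes\T$ and $\C\rtimes\C^\times$ are recovered from injective II$_1$ factors, in contrast with \cite{Co76}. Farah and Hirshberg \cite{FH} constructed a non-separable hyperfinite II$_1$ factor with trivial fundamental group and no outer automorphisms, under an additional set-theoretic axiom.
\end{rem}

\begin{prop}
Let $G$ be a connected semisimple Lie group with trivial center, regarded as a discrete group. If $C_r^*(G)\cong C_r^*(\Lambda)$ for a discrete group $\Lambda$, then $G\cong\Lambda$.
\end{prop}

\begin{proof}
The group $G$ is a finite product of non-amenable abstractly simple groups, so its amenable radical is trivial. By \cite{BKKO}, $C_r^*(G)$ has a unique tracial state. The isomorphism therefore preserves the canonical traces and extends to $LG\cong L\Lambda$. Apply Theorem \ref{thm:main}.
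\end{proof}

We end with a group outside Lie theory for which sparseness has a short proof.

\begin{thm}
The group $\Sym(\mathbb N)$ of all permutations of $\mathbb N$ is W$^*$-superrigid.
\end{thm}

\begin{proof}
Let $G=\Sym(\mathbb N)$ and $LG=L\Lambda$. Kechris and Rosendal \cite{KR} proved the following uniform version of a theorem of Bergman: if $G$ is the union of an increasing sequence of subsets $X_n$, then $X_n^{21}=G$ for some $n$. Let $X_n$ consist of those $g$ for which $u_g$ is within $1/42$ in $\|\cdot\|_2$ of a contraction supported on at most $n$ elements of $\Lambda$. These sets exhaust $G$ by the Kaplansky density theorem. So, for some $n$, every $u_g$ is within $1/2$ of an element supported on at most $n^{21}$ elements of $\Lambda$. Hence $\inf_gh_\Lambda(u_g)>0$.

The last two paragraphs of the proof of Theorem \ref{thm:main} now apply. We take for $G_0$ a countable subgroup with $LG_0=L\Lambda_0$ that contains the finitely supported permutations. Its finite index subgroups contain the finitary alternating group, so they have trivial centralizer in $G$.
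\end{proof}

\end{document}
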